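# An Evans–Krylov theorem on path space and the sharp threshold for Peng's $G$-martingale representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the solution of a uniformly parabolic path-dependent Hamilton–Jacobi–Bellman equation is classical when the data are Lipschitz for the $L^p$ norm of the path, with $p<2$. No differentiability of the data is needed. For the norm of $L^p(\mu)$, with $\mu$ any finite measure on the time axis, the second-order estimate holds at almost every time, with an integrable constant. As a consequence, Peng's complete representation of $G$-martingales holds for all such terminal values, and also for the corresponding $G$-BSDEs. The exponent is sharp: the representation fails for an $L^2$-Lipschitz terminal value. Moreover, there is a convex terminal value, $L^p$-Lipschitz for every $p>2$, whose $G$-martingale has a decreasing part that is not absolutely continuous.

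## 1. Introduction

### 1.1 Two problems and what was known

Let $\Sigma$ be a compact convex set of positive definite $d\times d$ matrices. Put $G(M)=\frac12\max_{a\in\Sigma}a:M$, where $a:M=\operatorname{tr}(aM)$. Let $B$ be the canonical process on $C_0([0,T];\mathbb R^d)$. Peng's $G$-expectation $\hat{\mathbb E}$ is the supremum of the expectations under the martingale laws with $d\langle B\rangle/dt\in\Sigma$ [P19, DHP].

The space $L^q_G$ is the completion of the Lipschitz cylinder variables under $(\hat{\mathbb E}|\cdot|^q)^{1/q}$. The spaces $M^q_G$ and $H^1_G$ are the completions of the adapted step processes with such values under $(\hat{\mathbb E}\int_0^T|\cdot|^q)^{1/q}$ and $\hat{\mathbb E}(\int_0^T|\cdot|^2)^{1/2}$.

Soner, Touzi and Zhang [STZ] and Song [S11] proved the decomposition
$$\hat{\mathbb E}_t[\xi]=\hat{\mathbb E}[\xi]+\int_0^tZ_s\cdot dB_s+K_t. \tag{1}$$
It holds for $\xi\in L_G^q$, $q>1$, with $Z\in H^1_G$ and $K$ a continuous nonincreasing $G$-martingale. It underlies the optional stopping theorem of Hu and Peng [HP]. (Optional stopping for Borel $\xi$ is due to Nutz and van Handel [NvH].)

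The decomposition does not identify $K$. **Peng's representation problem** asks for which $\xi$ one has
$$K_t=\frac12\int_0^t\eta_s:d\langle B\rangle_s-\int_0^tG(\eta_s)\,ds\qquad\text{with }\eta\in M^1_G. \tag{2}$$
The best previous results are as follows.

- Peng proved (2) for cylinder variables and conjectured it on $L^2_G$; see [P19] and the account in [S19]. Song [S12] proved uniqueness of $\eta$.
- Peng, Song and Zhang [PSZ] obtained a representation on the closure of the cylinder variables under a specially designed metric. Their $\eta$ belongs to a different completion from $M^1_G$.
- Song [S26, Theorem 7.1] recently constructed a nonincreasing $G$-martingale that is not of the form (2). His example is built from $\langle B\rangle$ and is Lipschitz in time. It does not address Lipschitz functionals of the path, or the absolute continuity of $K$.

Formally, $\eta$ is the second derivative, in the sense of Dupire [D, CF], of the solution of a fully nonlinear path-dependent PDE. This leads to the **regularity problem** for such equations.

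Their viscosity theory is well developed [ETZ, RTZ, Z]. Classical solutions are known for semilinear equations with smooth data [PW], and for linear equations depending on the current value and one integral of the path [BT]. In the fully nonlinear case, Bouchard, Loeper and Tan [BLT] showed, under structural conditions, that the solution inherits $C^{1+\alpha}$ regularity from the data. They left open the "(very difficult) question of whether a uniform ellipticity condition can regularize the solution". To my knowledge, no second-order regularity theorem was known for fully nonlinear equations with general path dependence.

We prove such a theorem. We then determine exactly the exponents $p$ for which every $L^p$-Lipschitz functional has Peng's representation.

### 1.2 Setting

Let $\mathbb D$ be the space of càdlàg paths $x:[0,T]\to\mathbb R^d$. Write $x^t=x_{\cdot\wedge t}$ and $\chi_t=\mathbf 1_{[t,T]}$. Fix $p\ge1$ and a finite Borel measure $\mu$ on $[0,T]$, and put
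$$\|x\|=\Big(\int|x_s|^p\,\mu(ds)\Big)^{1/p}.$$
We assume $\mu(\{T\})\ge1$. This is no restriction, since enlarging $\mu$ weakens the hypotheses below.

Let $A$ be a compact metric space. The data are a terminal functional $\xi(x)$ and coefficients $b(t,x,a)$, $\sigma(t,x,a)$, $f(t,x,c,z,a)$, continuous in $a\in A$. We assume that, for some $L,\lambda>0$ and $\beta\in(0,1]$:

**(A1)** We have $\sigma\sigma^\top\ge\lambda I$. The quantities $|b|$, $|\sigma|$ and $|f(t,x,c,0,a)|$ are at most $L$, and $f$ is $L$-Lipschitz in $(c,z)$.

**(A2)** We have $|\xi(x)-\xi(x')|\le L\|x-x'\|$. For $\phi=b,\sigma,f$, with the other arguments fixed,
$$|\phi(t,x)-\phi(t',x')|\le L\big(|t-t'|^{\beta/2}+\|x^t-x'^{\,t'}\|\big).$$

Given $(t,x)$, let $W$ be a Brownian motion started at time $t$, and let $\alpha$ be an $A$-valued control, progressively measurable for its filtration. Solve
$$X=x\ \text{ on }[0,t],\qquad dX_s=b(s,X,\alpha_s)\,ds+\sigma(s,X,\alpha_s)\,dW_s,$$
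$$dY_s=-f(s,X,Y_s,Z_s,\alpha_s)\,ds+Z_s\cdot dW_s,\qquad Y_T=\xi(X),$$
and set $u(t,x)=\sup_\alpha Y_t$. On continuous paths, $u$ is the unique viscosity solution [Z] of
$$\partial_tu+H(t,x,u,\partial_xu,\partial_x^2u)=0,\qquad u(T,\cdot)=\xi, \tag{3}$$
where
$$H(t,x,c,q,M)=\max_{a\in A}\Big\{\tfrac12\sigma\sigma^\top:M+b\cdot q+f(t,x,c,\sigma^\top q,a)\Big\}.$$
Dupire's derivative $\partial_tu(t,x)$ is the right derivative of $s\mapsto u(t+s,x^t)$ at $0$. The derivatives $\partial_xu$ and $\partial_x^2u$ are those of $y\mapsto u(t,x^t+y\chi_t)$ at $0$.

### 1.3 Results

Let $\bar\gamma=\bar\gamma(d,\lambda,L)$ be the Evans–Krylov exponent, recalled in (F5) below. For $p<2$, fix $0<\gamma<\min(\bar\gamma,\beta,2/p-1)$ and define
$$N(t)=\sup_{r>0}\ r^{-1-\gamma}\,\mu\big([t,t+r^2)\big)^{1/p},\qquad 0\le t<T.$$
Unless stated otherwise, constants $C$ depend only on $d,\lambda,L,\beta,\gamma,p,T$ and $\mu([0,T])$.

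**Theorem 1 (Evans–Krylov on path space).** *Let $1\le p<2$ and assume (A1) and (A2). Then $N\in L^1(0,T)$, and the following hold.*

*(a) If $N(t)<\infty$, then for every $x\in\mathbb D$ the Dupire derivatives of $u$ exist at $(t,x)$ and satisfy (3). They obey*
$$|\partial_xu|\le C,\qquad |\partial_tu|+|\partial_x^2u|\le C\,N(t)^{1/(1+\gamma)}.$$
*For all $0\le s\le T-t$ and $y\in\mathbb R^d$,*
$$\Big|u(t+s,x^t+y\chi_t)-u(t,x)-s\,\partial_tu-y\cdot\partial_xu-\tfrac12y^\top\partial_x^2u\,y\Big|\le CN(t)\big(\sqrt s+|y|\big)^{2+\gamma}. \tag{4}$$

*(b) For every continuous Itô process $X$ with bounded drift and diffusion coefficients,*
$$du(t,X)=\partial_tu\,dt+\partial_xu\cdot dX_t+\tfrac12\partial_x^2u:d\langle X\rangle_t\quad\text{on }[0,T].$$

*(c) If $\mu=dt+\delta_T$, then $u$ is a classical solution on $[0,T)\times\mathbb D$, and $|\partial_tu|+|\partial_x^2u|\le C(T-t)^{-1/2}$. For each $T'<T$, the three derivatives are Hölder continuous on $[0,T']\times\mathbb D$, with exponent $\gamma/(2+\gamma)$, for the distance $|t-t'|^{1/2}+\|x^t-x'^{\,t'}\|$.*

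**Theorem 2 (complete representation).** *Let $1\le p<2$. Let $\xi$ and $f(t,x,c,z)$ satisfy the conditions imposed on them in (A1) and (A2). Then there are a continuous adapted process $Y$ and processes $Z\in M^2_G$, $\eta\in M_G^1$ such that, with $K$ given by (2), quasi-surely*
$$Y_t=\xi(B)+\int_t^Tf(s,B,Y_s,Z_s)\,ds-\int_t^TZ_s\cdot dB_s-(K_T-K_t). \tag{5}$$
*In particular, taking $f=0$, Peng's representation (1)–(2) holds for $\xi$.*

*Moreover $|Z_t|\le C$ and $|\eta_t|\le CN(t)^{1/(1+\gamma)}$. If $\eta'$ is constructed from a second such terminal value $\xi'$, then*
$$|\eta_t-\eta'_t|\le CN(t)\,\sup_{\mathbb D}|\xi-\xi'|^{\gamma/(2+\gamma)}. \tag{6}$$
*Here $C$ and $\bar\gamma$ depend also on $\Sigma$.*

Equation (5) is the $G$-BSDE of [HJPS], now with $K$ identified. It is enough that $\xi$ be given and Lipschitz on continuous paths, since it extends to $\mathbb D$ by $x\mapsto\inf_\omega\{\xi(\omega)+L\|x-\omega\|\}$.

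The theorem covers cylinder variables, continuous averages, infinitely many monitoring dates, and the $L^1$ distance to an arbitrary set of paths. The bound on $\int_0^T|\eta_t|\,dt$ depends on $\mu$ only through its total mass.

**Theorem 3 (sharpness).** *Suppose that $G$ is not linear.*

*(a) There is a functional $\xi$, Lipschitz for the norm of $L^2(dt)$, for which no $Z\in H^1_G$ and $\eta\in M_G^1$ satisfy (1)–(2).*

*(b) There is a convex functional $\xi$, Lipschitz for the norm of $L^p(dt)$ for every $p\in(2,\infty]$, with the following property. Under a law with constant volatility, the measure $-dK$ in (1) charges a fixed Lebesgue null set with positive probability. Hence the identity in (2) fails for every pathwise integrable $\eta$, even under this single law.*

Thus, for nonlinear $G$, **every $L^p(dt)$-Lipschitz functional has Peng's representation if and only if $p<2$.** We do not decide whether $K$ is always absolutely continuous when $p=2$.

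### 1.4 Method

In time $r^2$ the state moves by about $r$. Changing the path by that amount on that time window costs $r^{1+2/p}$ in $L^p(dt)$. This is $o(r^2)$ exactly when $p<2$. We use this to show that finite-dimensional slices of $u$, which need not solve any PDE, are close at every scale to solutions of Markovian Bellman equations. We then adapt Caffarelli's perturbation method [C].

Path freezing is used for other purposes in [ETZ, BLT], and $L^p$ path metrics are used in [RTZ]. Our proof of the Itô formula uses regularization in the style of Russo and Vallois [RV].

The counterexamples use Lipschitz statistics that locate a change in volatility. Theorem 3(a) also uses Song's alternating test functions [S12]. The device of letting the initial volatility select a frequency appears in [S26] as well.

## 2. Quoted results

**(F1) Dynamic programming** ([TZ, Theorem 3.4], [Z, Section 2.2]). For $t\le t'$, the value $u(t,x)$ is unchanged if the backward equation is solved on $[t,t']$ with terminal value $u(t',X)$. This is stated there for continuous initial paths. A fixed càdlàg history is merely a parameter in the data.

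**(F2) The Markovian case** ([P92, BL]). If the data depend only on time and the current state, the value function is a continuous viscosity solution of the finite-dimensional Bellman equation.

**(F3) BSDE stability** ([EPQ]). For two BSDEs on $[t,t']$ with Lipschitz generators $g,g'$ and terminal values $\zeta,\zeta'$,
$$E|Y_t-Y'_t|^2\le C\,E\Big[|\zeta-\zeta'|^2+\int_t^{t'}|g-g'|^2(s,Y'_s,Z'_s)\,ds\Big].$$

We call an operator *elliptic* if adding $M'\ge0$ to its matrix argument increases it by an amount between $\frac\lambda2\operatorname{tr}M'$ and $\frac{L^2}2\operatorname{tr}M'$. The Hamiltonian $H$ is elliptic, and convex in $M$.

Put $Q_r=[0,r^2)\times\{|y|<r\}$. A *solution in $Q_r$* is a continuous function on $Q_r$ that is a viscosity solution in its interior. Our equations run backward in time, so interior estimates hold up to $s=0$. A *polynomial* always has the form
$$\Pi(s,y)=c+q\cdot y+\tau s+\tfrac12y^\top My,\qquad |\Pi|:=|c|+|q|+|\tau|+|M|.$$

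**(F4) Krylov–Safonov** ([KS, W]). Let $\tilde H$ be continuous and elliptic, with $|\tilde H(s,y,q,0)|\le1+|q|$. Solutions of $\partial_sw+\tilde H(s,y,Dw,D^2w)=0$ in $Q_1$ with $|w|\le2$ satisfy a Hölder estimate on each $Q_r$, $r<1$. The estimate depends only on $d,\lambda,L,r$.

**(F5) Evans–Krylov** ([E, K]; for viscosity solutions, [W]). There are $\bar\gamma\in(0,1)$ and $C_0$, depending only on $d,\lambda,L$, with the following property. Let $F$ be convex and elliptic with $F(0)=0$. Let $w$ solve $\partial_sw+F(D^2w)=0$ in $Q_1$, with $|w|\le2$. Then there is a polynomial $\Pi$ solving the same equation, with $|\Pi|\le C_0$ and
$$|w-\Pi|\le C_0r^{2+\bar\gamma}\quad\text{on }Q_r,\qquad r\le\tfrac12.$$

## 3. Markovian approximation at every scale

**Lemma 4.** *We have $N(t)\ge(T-t)^{-(1+\gamma)/2}$ and $\int_0^TN(t)\,dt\le C$.*

*Proof.* For the first claim, let $r\downarrow\sqrt{T-t}$ and use $\mu(\{T\})\ge1$.

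Since $\mu([t,t+r^2))$ is nondecreasing in $r$,
$$N(t)\le(1+\gamma)\int_0^\infty r^{-2-\gamma}\mu([t,t+r^2))^{1/p}\,dr.$$
By Fubini's theorem and Jensen's inequality,
$$\int_0^T\mu([t,t+r^2))^{1/p}\,dt\le C\min(r^2,T)^{1/p}.$$
The right side is integrable against $r^{-2-\gamma}dr$, because $\gamma<2/p-1$. ∎

**Lemma 5.** *We have $|u(t,x)-u(t',x')|\le C\big(|t-t'|^{1/2}+\|x^t-x'^{\,t'}\|\big)$.*

*Proof.* First let $t=t'$, and drive $X$ and $X'$ by the same control. Put $\Delta_s=(X_s-x_t)-(X'_s-x'_t)$ for $s\geq t$. Then
$$\|X^s-X'^{\,s}\|\le\|x^t-x'^{\,t}\|+C\sup_{[t,s]}|\Delta|.$$
Doob's and Gronwall's inequalities give $E\sup_{[t,T]}|\Delta|^2\le C\|x^t-x'^{\,t}\|^2$. Now (F3) gives the claim.

Next let $t<t'$. By the first case,
$$E|u(t',X)-u(t',x^t)|^2\le C\,E\sup_{[t,t']}|X-x_t|^2\le C(t'-t).$$
Apply (F1), and then (F3) with $g'=0$ and $\zeta'=u(t',x^t)$. This gives $|u(t,x)-u(t',x^t)|\le C\sqrt{t'-t}$. The first case bounds $|u(t',x^t)-u(t',x')|$, which completes the proof. ∎

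Fix $(t,x)$ with $t<T$. Define a slice of $u$ and its Hamiltonian by
$$x[y]=x^t+y\chi_t,\qquad v(s,y)=u(t+s,x[y]),\qquad H_0(s,y,\cdot)=H(t+s,x[y],\cdot).$$

**Lemma 6.** *For $0<r\le\sqrt{T-t}$ there is a solution $w_r$ of*
$$\partial_sw_r+H_0(s,y,w_r,Dw_r,D^2w_r)=0\quad\text{in }[0,r^2)\times\mathbb R^d$$
*such that*
$$|v-w_r|\le C\,r\,\mu([t,t+r^2))^{1/p}\le CN(t)\,r^{2+\gamma}.$$

*Proof.* Consider the Markovian control problem on $[0,r^2]$ with coefficients $\phi(t+s,x[y],\cdot)$, for $\phi=b,\sigma,f$, and terminal function $v(r^2,y)$. These data are Lipschitz in $y$, by (A2) and Lemma 5. Let $w_r$ be the value function. By (F2), it solves the stated equation.

Fix $(s,y)$ and a control. Let $X$ be the path-dependent state started from $(t+s,x[y])$, and put $V_l=X_{t+l}-x_t$ for $0\le l\le r^2$. Thus $V=y$ on $[0,s]$. Let $\tilde V$ be the Markovian state started from $(s,y)$, with the same control and noise.

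The paths $X^{t+l}$ and $x[V_l]$ agree outside $[t,t+l)$. On that interval they differ by at most the oscillation of $V$. Writing $m=\mu([t,t+r^2))^{1/p}$, we get
$$\|X^{t+l}-x[V_l]\|\le m\operatorname{osc}_{[0,r^2]}V=:\Theta,\qquad E\Theta^2\le Cm^2r^2.$$
So $V$ solves the Markovian state equation up to errors of size $L\Theta$ in the coefficients. Doob's and Gronwall's inequalities give $E\sup_{[s,r^2]}|V-\tilde V|^2\le Cm^2r^2$.

The generators of the two backward equations differ by at most $C(\Theta+\sup|V-\tilde V|)$. By Lemma 5, the same bound holds for the difference of the terminal values $u(t+r^2,X)$ and $v(r^2,\tilde V_{r^2})$. By (F3), the two payoffs differ by at most $Cmr$. Take the supremum over controls and use (F1). ∎

## 4. Proof of Theorem 1

Fix $\theta\in(0,\frac12)$ with $C_0\theta^{\bar\gamma}\le\theta^\gamma/8$. We need the following form of Caffarelli's approximation lemma.

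**Lemma 7.** *There is $\delta>0$ with the following property. Let $F$ be convex and elliptic, with $F(0)=0$. Let $\tilde H$ be continuous and elliptic, with*
$$|\tilde H(s,y,q,M)-F(M)|\le\delta(1+|q|+|M|).$$
*Let $w$ solve $\partial_sw+\tilde H(s,y,Dw,D^2w)=0$ in $Q_1$, with $|w|\le2$. Then there is a polynomial $\Pi$ with*
$$|\Pi|\le C_0+1,\qquad \partial_s\Pi+F(D^2\Pi)=0,\qquad |w-\Pi|\le\tfrac14\theta^{2+\gamma}\ \text{ on }Q_\theta.$$

*Proof.* Suppose that $(F_n,\tilde H_n,w_n)$ violates the claim with $\delta=1/n$. The $F_n$ are uniformly Lipschitz, and (F4) applies to the $w_n$. Hence, along a subsequence, $F_n\to F$, $\tilde H_n\to F$ and $w_n\to w$ locally uniformly.

By stability of viscosity solutions, $\partial_sw+F(D^2w)=0$. Take the polynomial $\Pi$ given by (F5), so that $|w-\Pi|\le\theta^{2+\gamma}/8$ on $Q_\theta$. For large $n$, the polynomial $\Pi+(F-F_n)(D^2\Pi)\,s$ has all the required properties for $w_n$. This is a contradiction. ∎

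### Proof of (a)

Fix $(t,x)$ with $N=N(t)<\infty$, and put $F_0(q,M)=H(t,x,u(t,x),q,M)$. For $(s,y)\in Q_r$ with $r\le\min(1,\sqrt{T-t})$, the hypotheses give
$$|H_0(s,y,c,q',M)-F_0(q,M)|\le C\big[r^\beta(1+|q|+|M|)+|c-v(0,0)|+|q'-q|\big]. \tag{7}$$

Set
$$r_0=\kappa N^{-1/(1+\gamma)},\qquad r_k=\theta^kr_0,\qquad \Lambda=C_*r_0^{-1-\gamma}=C_*\kappa^{-1-\gamma}N.$$
The small constant $\kappa\le\min(1,T^{-1/2})$ will be chosen below. By Lemma 4, $r_0\le\kappa\sqrt{T-t}\le1$.

Let $\Pi_0=v(0,0)-F_0(0,0)s$. By Lemmas 5 and 6, we can choose $C_*\ge1$, independent of $\kappa$, $t$ and $x$, so that
$$|v-\Pi_0|\le\Lambda r_0^{2+\gamma}\ \text{ on }Q_{r_0},\qquad |v-w_r|\le\tfrac14\theta^{2+\gamma}\Lambda r^{2+\gamma}\ \text{ on }Q_r\quad(r\le r_0). \tag{8}$$

We construct polynomials $\Pi_k$, with coefficients $(c_k,q_k,\tau_k,M_k)$, such that:

1. $\tau_k+F_0(q_k,M_k)=0$.
2. $|v-\Pi_k|\le\Lambda r_k^{2+\gamma}$ on $Q_{r_k}$.
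3. $|c_{k+1}-c_k|+r_k|q_{k+1}-q_k|+r_k^2\big(|\tau_{k+1}-\tau_k|+|M_{k+1}-M_k|\big)\le(C_0+2)\Lambda r_k^{2+\gamma}$.

The polynomial $\Pi_0$ satisfies 1 and 2. Suppose that $\Pi_0,\dots,\Pi_k$ have been constructed. In the induction step, all constants $C$ are independent of $\kappa$ and $k$. Summing property 3, and using $\Lambda r_0^\gamma\ge1$, we obtain
$$1+|q_k|+|M_k|\le C\Lambda r_0^\gamma. \tag{9}$$

*Rescaling.* Write $r=r_k$ and $\varepsilon=\Lambda r^\gamma$. On $Q_1$ define
$$w(s,y)=\frac{(w_r-\Pi_k)(r^2s,ry)}{\varepsilon r^2}.$$
Then $|w|\le2$, by property 2 and (8). The function $w$ solves $\partial_sw+\tilde H(s,y,Dw,D^2w)=0$, where
$$\tilde H(s,y,q,M)=\frac{\tau_k+H_0\big(r^2s,\;ry,\;w_r(r^2s,ry),\;q_k+rM_ky+\varepsilon rq,\;M_k+\varepsilon M\big)}\varepsilon.$$
Let $F(M)=\varepsilon^{-1}[\tau_k+F_0(q_k,M_k+\varepsilon M)]$. Both operators are continuous and elliptic. The operator $F$ is convex, and $F(0)=0$ by property 1.

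On $Q_r$ we have $|w_r-v(0,0)|\le\varepsilon r^2+Cr$. So (7), (9) and $\gamma<\beta$ give
$$\begin{aligned}|\tilde H-F|&\le Cr^\beta(1+|q|+|M|)+Cr^\beta\varepsilon^{-1}(1+|q_k|+|M_k|)\\ &\le Cr^\beta(1+|q|+|M|)+Cr^{\beta-\gamma}r_0^\gamma\\ &\le Cr_0^\beta(1+|q|+|M|).\end{aligned}$$
Choose $\kappa$ so small that $Cr_0^\beta\le\delta$. Lemma 7 then supplies a polynomial $\Pi$.

*The next polynomial.* Put
$$\Pi_{k+1}(s,y)=\Pi_k(s,y)+\varepsilon r^2\,\Pi(s/r^2,y/r)+\tau's,$$
with $\tau'$ chosen so that property 1 holds at step $k+1$. The equation for $\Pi$ says that $\tau_{k+1}-\tau'+F_0(q_k,M_{k+1})=0$. Therefore
$$|\tau'|\le C|q_{k+1}-q_k|\le C\varepsilon r\le\tfrac14\theta^{2+\gamma}\varepsilon,$$
after a final reduction of $\kappa$. Property 3 follows.

On $Q_{\theta r}$, write $v-\Pi_{k+1}$ as the sum of $v-w_r$, the rescaled difference $w-\Pi$, and $-\tau's$. Each term is at most $\frac14\theta^{2+\gamma}\varepsilon r^2$ in absolute value. This proves property 2 and completes the induction.

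*The limit.* By property 3, the $\Pi_k$ converge to a polynomial $\Pi_\infty$, with coefficients $(v(0,0),q,\tau,M)$. They satisfy
$$\tau+F_0(q,M)=0,\qquad |q|\le C\Lambda r_0^{1+\gamma}\le C,\qquad |\tau|+|M|\le C\Lambda r_0^\gamma\le CN^{1/(1+\gamma)}.$$
Also $|v-\Pi_\infty|\le C\Lambda r_k^{2+\gamma}$ on every $Q_{r_k}$. Writing $\rho=\sqrt s+|y|$, this gives $|v-\Pi_\infty|\le CN\rho^{2+\gamma}$ for $\rho<r_0$. For $\rho\ge r_0$, Lemma 5 and the bounds on the coefficients give
$$|v-\Pi_\infty|\le C(\rho+\rho^2/r_0)\le CN\rho^{2+\gamma}.$$

Taking $y=0$ shows that $\tau=\partial_tu(t,x)$. The expansion also holds, with the same constant, at every base path $x[y]$. By the converse of Taylor's theorem (Campanato's characterization of Hölder spaces), $y\mapsto u(t,x[y])$ is of class $C^{2,\gamma}$, with $q=\partial_xu(t,x)$ and $M=\partial_x^2u(t,x)$. This proves (a).

### Proof of (b)

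Write $dX=\mathsf b\,dt+d\mathsf m$, where $\mathsf m$ is a continuous martingale with $d\langle\mathsf m\rangle=\mathsf a\,dt$. In this proof, constants may depend on the bounds for $\mathsf a$ and $\mathsf b$.

Let $U_t=u(t,X)$, which is continuous by Lemma 5. Let $\vartheta_t,Z_t,\eta_t$ be the three derivatives at $(t,X)$, set to zero when $N(t)=\infty$. They are limits of difference quotients, so they are progressively measurable. By (a) and Lemma 4, $|Z_t|\le C$ and $|\vartheta_t|+|\eta_t|\le CN(t)$.

Fix $T'<T$ and $0<h<T-T'$, and put $\Delta_t=X_{t+h}-X_t$. The paths $X^{t+h}$ and $X^t+\Delta_t\chi_t$ agree outside $[t,t+h)$. Hence
$$E\big|U_{t+h}-u(t+h,X^t+\Delta_t\chi_t)\big|\le C\sqrt h\,\mu([t,t+h))^{1/p}\le CN(t)h^{1+\gamma/2}.$$
Together with (4), this gives
$$U_{t+h}-U_t=h\vartheta_t+Z_t\cdot\Delta_t+\tfrac12\eta_t:\Delta_t\Delta_t^\top+R_t,\qquad E|R_t|\le CN(t)h^{1+\gamma/2}.$$
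Divide by $h$, integrate over $[0,T']$, and let $h\to0$. The left side tends to $U_{T'}-U_0$. The remainder tends to zero in $L^1$, since $N$ is integrable.

By the stochastic Fubini theorem, the first-order term equals $\int_0^TZ^h_s\cdot dX_s$, where
$$Z^h_s=h^{-1}\int_{s-h}^sZ_t\mathbf 1_{[0,T']}(t)\,dt.$$
These integrands converge boundedly and almost everywhere to $Z\mathbf 1_{[0,T']}$. So this term tends to $\int_0^{T'}Z\cdot dX$ in $L^2$.

For the second-order term, put
$$J_t=(\mathsf m_{t+h}-\mathsf m_t)(\mathsf m_{t+h}-\mathsf m_t)^\top-\int_t^{t+h}\mathsf a_s\,ds.$$
Then $\Delta_t\Delta_t^\top=\int_t^{t+h}\mathsf a_s\,ds+J_t+J'_t$, with $E|J'_t|\le Ch^{3/2}$. The contribution of $J'$ vanishes in the limit. The first summand contributes $\frac12\int_0^{T'}\eta_t:\mathsf a_t\,dt$, by Lebesgue differentiation and dominated convergence.

It remains to treat $J$. We have $E[J_t|\mathcal F_t]=0$ and $E|J_t|^2\le Ch^2$. On the set of times where $N\le n$, the variables $\eta_t:J_t$ and $\eta_{t'}:J_{t'}$ are orthogonal in $L^2$ whenever $|t-t'|>h$. Splitting the integral according to whether $N\le n$, we get
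$$E\Big|\frac1h\int_0^{T'}\eta_t:J_t\,dt\Big|\le Cn\sqrt h+C\int_{\{N>n\}}N(t)\,dt.$$
Let $h\to0$ and then $n\to\infty$. This proves the formula at each $T'<T$. Continuity gives it simultaneously on $[0,T]$.

### Proof of (c)

For $\mu=dt+\delta_T$, the inequality $2/p>1+\gamma$ gives $N(t)\le C(T-t)^{-(1+\gamma)/2}$. So (a) applies at every $t<T$ and gives the stated bounds.

Let $t,t'\le T'$ and $\Delta=|t-t'|^{1/2}+\|x^t-x'^{\,t'}\|$. Constants may now depend on $T'$. Since $\|\chi_t-\chi_{t'}\|=|t-t'|^{1/p}\le C\Delta$, Lemma 5 shows that the slices at $(t,x)$ and $(t',x')$ differ by at most $C\Delta$ for $|y|\le1$.

By (4), their Taylor polynomials differ by at most $C(\Delta+r^{2+\gamma})$ on $Q_r$, for all small $r$. Their coefficients therefore differ by at most $C(\Delta r^{-2}+r^\gamma)$. For small $\Delta$, take $r=\Delta^{1/(2+\gamma)}$. For other $\Delta$, use the boundedness of the derivatives. ∎

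## 5. Proof of Theorem 2

Apply Theorem 1 with $A=\Sigma$, $b=0$, $\sigma=a^{1/2}$ and generator $f(t,x,c,a^{-1/2}z)$. Then $H=G(M)+f(t,x,c,q)$. Put
$$Y_t=u(t,B),\qquad Z_t=\partial_xu(t,B),\qquad \eta_t=\partial_x^2u(t,B),$$
with $Z_t=0$ and $\eta_t=0$ when $N(t)=\infty$. Parts (a) and (b) give the stated bounds, and they give (5) under each martingale law with $d\langle B\rangle/dt\in\Sigma$.

We must show that $Z\in M_G^2$ and $\eta\in M^1_G$. The $G$-integrals then agree with the Itô integrals under each of these laws, so (5) holds quasi-surely.

Let $U_t(y)=u(t,B^t+y\chi_t)$, and let $(e_i)$ be the standard basis of $\mathbb R^d$. Define
$$(Z_t^r)_i=\frac{U_t(re_i)-U_t(0)}r,\qquad (\eta^r_t)_{ij}=\frac{U_t(re_i+re_j)-U_t(re_i)-U_t(re_j)+U_t(0)}{r^2}.$$
By Lemma 5, these are bounded continuous functions of $B^t$. Such functions are $L^2_G$-limits of cylinder variables observed up to time $t$ [DHP]. Lemma 5 also gives, for $s\le t$,
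$$|Z^r_t-Z^r_s|+|\eta_t^r-\eta_s^r|\le C_r\Big(\sqrt{t-s}+\operatorname{osc}_{[s,t]}B+\mu([s,t))^{1/p}\Big).$$
Freeze $Z^r$ and $\eta^r$ at the left endpoints of a uniform grid $(t_i)$ of mesh $h$. The squared error in the $M^2_G$ norm is at most
$$C_r\Big(h+h\sum_i\mu([t_i,t_{i+1}))^{2/p}\Big)\le C_rh.$$
Hence $Z^r,\eta^r\in M_G^2$.

By (4), we have the deterministic bounds
$$|\eta_t-\eta^r_t|\le CN(t)r^\gamma\quad(r>0),\qquad |Z_t-Z_t^r|\le C\min(1,N(t)r)\quad(r\le1).$$
Since $N\in L^1$, letting $r\to0$ shows that $\eta\in M_G^1$ and $Z\in M^2_G$.

When $f=0$, the process $Y=Y_0+\int Z\cdot dB+K$ is a $G$-martingale [P19], and $Y_T=\xi$. So $Y_t=\hat{\mathbb E}_t[\xi]$.

Finally, let $\epsilon=\sup|\xi-\xi'|$. By (F3), $|u-u'|\le C\epsilon$. Comparing difference quotients gives $|\eta_t-\eta_t'|\le C(\epsilon r^{-2}+N(t)r^\gamma)$. Since $N$ is bounded below, the choice $r=\epsilon^{1/(2+\gamma)}$ proves (6). ∎

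## 6. Proof of Theorem 3

### 6.1 Preliminaries

Since $\Sigma$ is not a single point, there is a vector $\nu$ such that $\nu^\top a\nu$ ranges over an interval $[\underline\sigma^2,\bar\sigma^2]$ with $0<\underline\sigma<\bar\sigma$. We write the proof for $d=1$. In general, apply the functionals below to $\nu\cdot B$, and realize each constant variance by a constant matrix in $\Sigma$. By Brownian scaling, we may choose $T$ freely.

Let $\mathbb P$ be the law of $\int\sigma(s)\,dW_s$, for a deterministic function $\sigma(\cdot)$ with values in $[\underline\sigma,\bar\sigma]$. Write $\mathbb P_t$ for the law obtained by replacing $\sigma(\cdot)$ by $\bar\sigma$ after time $t$.

**Lemma 8.** *Let $\xi$ be Lipschitz on $\mathbb D$ for the supremum norm. Then $\xi\in L^q_G$ for all $q\geq1$. If, in addition, $y\mapsto\xi(x+y\chi_s)$ is convex for all $x$ and all $s>t$, then*
$$E_{\mathbb P}\big[\mathbf 1_{\mathcal E}\,\hat{\mathbb E}_t[\xi]\big]=E_{\mathbb P_t}[\mathbf 1_{\mathcal E}\,\xi]\qquad\text{for all }\mathcal E\in\mathcal F_t.$$

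*Proof.* For a partition $\pi=(t_j)$ containing $t$, put $\xi^\pi=\xi\big(\sum_j(B_{t_j}-B_{t_{j-1}})\chi_{t_j}\big)$. These are Lipschitz cylinder variables, and $\hat{\mathbb E}|\xi^\pi-\xi|^q\to0$ as the mesh tends to zero.

Under the convexity assumption, $\xi^\pi$ is separately convex in the increments after $t$. For convex Lipschitz $\psi$, one has $\hat{\mathbb E}[\psi(B_h)]=E[\psi(\bar\sigma W_h)]$ [P19]. Integration in one increment preserves convexity in the others. So the backward recursion defining $\hat{\mathbb E}_t[\xi^\pi]$ is Gaussian integration with volatility $\bar\sigma$. This proves the identity for $\xi^\pi$, and we pass to the limit. ∎

Fix $\varphi\in C_c^1(0,1)$ with $\int\varphi^2=1$, and let $c_\varphi=\|\varphi'\|_{L^2}$. For an interval $J=(s_0,s_0+h)$, define
$$g_J(x)=-h^{-3/2}\int_J\varphi'\Big(\frac{s-s_0}h\Big)x_s\,ds.$$
We use three properties.

- **(G1)** For disjoint intervals of length $h$, we have $\big(\sum_Jg_J(x)^2\big)^{1/2}\le c_\varphi h^{-1}\|x\|_{L^2(\bigcup J)}$.
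- **(G2)** We have $g_J(\chi_s)=h^{-1/2}\varphi((s-s_0)/h)$, which vanishes for $s\notin J$.
- **(G3)** Suppose that the volatility is deterministic, and equals a constant $\sigma_J$ on each of a family of disjoint intervals $J$. Then the $g_J(B)$ are independent centered Gaussian variables with variances $\sigma_J^2$.

The first is the Cauchy–Schwarz inequality, and the second is direct integration. The third follows from $g_J(B)=h^{-1/2}\int\varphi((s-s_0)/h)\,dB_s$.

### 6.2 Proof of (a)

Take $T=3$.

**Step 1: sets that locate a change of volatility.** Fix $\underline\sigma<\sigma_1<\sigma_2<\bar\sigma$. Let $R_k$ be the root mean square of the first $k$ terms of a standard Gaussian sequence. By the strong law of large numbers, there is an integer $m$ with $(\sigma_2-\sigma_1)\sqrt m\ge1$ and
$$P\big(\underline\sigma R_k\le\sigma_1\text{ and }\bar\sigma R_k\ge\sigma_2\text{ for all }k\ge m\big)\ge0.95.$$

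For even $n$, put $t_i=1+i/n$ for $0\le i\le n$, and $h=1/(mn)$. Divide $[1,2]$ into $mn$ intervals $J$ of length $h$, and let $g(x)=(g_J(x))_J\in\mathbb R^{mn}$. For $z\in\mathbb R^{mn}$ and $i<k$, let $|z|_{i,k}$ be the Euclidean norm of the coordinates with $J\subset[t_i,t_k]$. Define
$$\mathcal A_i=\Big\{z:\ |z|_{k,i}\le\sigma_1\sqrt{m(i-k)}\ \text{ for all }k<i,\quad |z|_{i,k}\ge\sigma_2\sqrt{m(k-i)}\ \text{ for all }k>i\Big\}.$$

For $i<k$, the seminorm $|\cdot|_{i,k}$ shows that $\operatorname{dist}(\mathcal A_i,\mathcal A_k)\ge1$. If the volatility is $\underline\sigma$ on $(1,t_i)$ and $\bar\sigma$ afterwards, then $g(B)\in\mathcal A_i$ with probability at least $0.9$, by (G3). Let $\mathcal A$ be the union of the $\mathcal A_i$ with $i$ even.

**Step 2: selecting a frequency.** Choose a compact set $\mathcal S\subset C_0[0,1]$ of Wiener measure at least $\frac12$, all of whose paths have dyadic quadratic variation $1$. Its positive multiples are pairwise disjoint.

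Take $a_j\in(\underline\sigma,\bar\sigma)$ strictly decreasing to $\underline\sigma$. The sets $a_j\mathcal S$ and $\underline\sigma\mathcal S\cup\bigcup_{k\ne j}a_k\mathcal S$ are disjoint and compact in $L^2(0,1)$. Let $\delta_j>0$ be their distance. Choose even integers $n_j\to\infty$ with $h_j=1/(mn_j)\le\delta_j$. Let $g^j$ and $\mathcal A^j$ be the objects of Step 1 for $n=n_j$.

**Step 3: the functional.** Put $\ell(x)=\int_2^3x_s\,ds$ and $R=8\bar\sigma$. Define
$$\zeta_j(x)=\Big[h_j-h_j\operatorname{dist}(g^j(x),\mathcal A^j)^2-\operatorname{dist}_{L^2(0,1)}(x,a_j\mathcal S)-(|\ell(x)|-R)_+^2\Big]_+.$$
Let $\Gamma=1+\|\varphi\|_\infty^2$. Let $\Phi$ be a convex Lipschitz function with $\Phi(l)=\Gamma l^2$ for $|l|\le R+2$. Set
$$\xi=\Phi(\ell)+\sup_j\zeta_j.$$

Each of the three subtracted terms can be truncated at $h_j\le1$ without changing $\zeta_j$. After truncation, their Lipschitz constants in $L^2(0,3)$ are at most $2c_\varphi$, $1$ and $2$ respectively, the first by (G1). So $\xi$ is $L^2$-Lipschitz.

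We claim that $\xi$ is convex along every line $y\mapsto x+y\chi_s$ with $s>1$. The distance to $a_j\mathcal S$ is constant along this line, and $\ell^2-(|\ell|-R)_+^2$ is convex along it. If $s\ge2$, then $g^j$ is constant along it too.

If $1<s<2$, then $\ell(\chi_s)=1$, and $h_j|g^j(\chi_s)|^2\le\|\varphi\|_\infty^2$ by (G2). The function $|z|^2-\operatorname{dist}(z,\mathcal A^j)^2$ is a supremum of affine functions. Hence $\|\varphi\|_\infty^2\ell^2-h_j\operatorname{dist}(g^j,\mathcal A^j)^2$ is convex along the line.

In both cases $\Gamma\ell^2+\sup_j\zeta_j$ is convex along the line, being a supremum of convex functions. So $\xi$ is convex where $|\ell|<R+2$. Where $|\ell|>R+1$, all the $\zeta_j$ vanish and $\xi=\Phi(\ell)$. Convexity is a local property, so the claim follows.

**Step 4: oscillation.** Let $\mathbb P^j$ have volatility $a_j$ on $[0,1]$ and $\underline\sigma$ afterwards. The event $\mathcal E_j=\{B|_{[0,1]}\in a_j\mathcal S\}$ has $\mathbb P^j$-probability at least $\frac12$. On it, $\zeta_k=0$ for $k\ne j$, because $\delta_k\ge h_k$. By Lemma 8, for $t\in[1,2]$,
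$$F_j(t):=E_{\mathbb P^j}\big[\hat{\mathbb E}_t[\xi]\,\big|\,\mathcal E_j\big]=E_{\mathbb P^j_t}[\Phi(\ell)\,|\,\mathcal E_j]+E_{\mathbb P_t^j}[\zeta_j\,|\,\mathcal E_j].$$

Under $\mathbb P_t^j$ and given $\mathcal F_1$, the variable $\ell$ is Gaussian with mean $B_1$ and variance
$$\underline\sigma^2(t-1)+\bar\sigma^2(2-t)+\bar\sigma^2/3.$$
Since $\Phi$ is Lipschitz and this variance is bounded below, the first term of $F_j$ has a second derivative in $t$ that is bounded uniformly in $j$.

For the second term, note that $0\le\zeta_j\le h_j$. Chebyshev's inequality gives $\mathbb P_t^j(|\ell|>R\,|\,\mathcal E_j)\le6\bar\sigma^2/R^2<0.1$. Also, $g^j(B)$ is independent of $\mathcal E_j$. By Step 1, the second term at $t=t_i$ is at least $0.8h_j$ for even $i$, and at most $0.1h_j$ for odd $i$. Since $n_j$ is even and $n_jh_j=1/m$,
$$\sum_{i=0}^{n_j-1}(-1)^i\big(F_j(t_{i+1})-F_j(t_i)\big)\le-\frac{0.7}m+O(1/n_j). \tag{10}$$

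Now suppose that (1)–(2) hold. Put $\psi=\frac12\underline\sigma^2\eta-G(\eta)$, which belongs to $M_G^1$. Let $\epsilon_j=(-1)^i$ on $(t_i,t_{i+1}]$. The left side of (10) equals $E_{\mathbb P^j}[\int_1^2\epsilon_j\psi\,ds\,|\,\mathcal E_j]$, so its absolute value is at most
$$2\,\hat{\mathbb E}\Big|\int_1^2\epsilon_j(s)\psi_s\,ds\Big|.$$
This tends to zero for bounded step processes $\psi$, and hence, by density, for all $\psi\in M^1_G$. That contradicts (10). ∎

### 6.3 Proof of (b)

Take $T=1$. Fix any $\sigma_0\in[\underline\sigma,\bar\sigma)$, let $\mathbb P$ be the law of $\sigma_0W$, and put $\sigma_*=(\sigma_0+\bar\sigma)/2$.

**Step 1: a Cantor set.** For binary words $w$ of length $k$, define closed intervals $I_w$ of length $2^{-k}/(k+1)$ as follows. Start from $I_\emptyset=[0,1]$, and let $I_{w0}$ and $I_{w1}$ be the left and right end pieces of $I_w$. The open gap $J_w$ between them has length $2^{-k}/((k+1)(k+2))$. The set
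$$\mathcal C=\bigcap_k\bigcup_{|w|=k}I_w$$
is Lebesgue null.

**Step 2: the functional.** For $|w|=k$, divide $J_w$ into $n_k=n_*(k+2)^5$ equal intervals $J$. The integer $n_*$ is chosen below. Put $c_k=1+1/(k+1)$, and define
$$\hat\sigma_w(x)=\Big(\frac1{n_k}\sum_{J\subset J_w}g_J(x)^2\Big)^{1/2},\qquad S_w=2^{-k}\,\frac{c_k+c_{k+1}}2\cdot\frac{\hat\sigma_w-\sigma_*}{\bar\sigma-\sigma_*}.$$
For a branch $\iota=(\iota_1,\iota_2,\dots)\in\{0,1\}^{\mathbb N}$, let $\iota|k$ be its initial word of length $k$. Set
$$\xi=\sup_\iota\sum_{k\ge0:\ \iota_{k+1}=0}S_{\iota|k}. \tag{11}$$

By (G1) and Hölder's inequality, the $L^p$-Lipschitz constant of $S_w$, for $p\geq2$, is at most
$$C2^{-k}n_k^{1/2}|J_w|^{-1/2-1/p}\le C(k+2)^{9/2}\,2^{-k(1/2-1/p)},$$
with $C$ independent of $w$. This is summable in $k$ for every $p>2$. Also $|S_w(0)|\le C2^{-k}$. So $\xi$ is finite, and it is $L^p$-Lipschitz for all $p>2$. It is convex, because each $\hat\sigma_w$ is a seminorm.

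**Step 3: a coupling.** For $t\in\mathcal C$, every gap lies entirely on one side of $t$. Put $\sigma_w(t)=\sigma_0$ if $J_w$ lies to the left of $t$, and $\sigma_w(t)=\bar\sigma$ otherwise. By (G3), the family $(\hat\sigma_w)$ has under $\mathbb P_t$ the law of $(\sigma_w(t)R_w)$. Here the $R_w$ are independent, and $n_kR_w^2$ is chi-squared with $n_k$ degrees of freedom.

Let $\Xi(t)$ be the value of (11) at $\hat\sigma_w=\sigma_w(t)R_w$. Then $\Xi$ is nonincreasing on $\mathcal C$, and Lemma 8 gives
$$E_{\mathbb P}\big[\hat{\mathbb E}_t[\xi]\big]=E[\Xi(t)],\qquad t\in\mathcal C. \tag{12}$$

Let $\epsilon=(\bar\sigma-\sigma_*)/(4\bar\sigma)$. Let $\mathcal E$ be the event that $|R_w-1|\le\epsilon(|w|+2)^{-2}$ for all $w$. The chi-squared tail bound gives
$$P(\mathcal E^c)\le\sum_{k\ge0}2^{k+1}e^{-n_*\epsilon^2(k+2)/8},$$
and we choose $n_*$ so that this is at most $\frac12$. Since $c_k-c_{k+1}\ge(k+2)^{-2}$, on $\mathcal E$ we have, for $|w|=k$:

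- $S_w\le0$ if $J_w$ lies to the left of $t$;
- $2^{-k}c_{k+1}\le S_w\le2^{-k}c_k$ if $J_w$ lies to the right of $t$.

**Step 4: the maximizing branch.** We claim that, on $\mathcal E$, the supremum defining $\Xi(t)$ is attained at the branch $\tau$ with $t\in\bigcap_kI_{\tau|k}$.

All the terms of $\tau$ come from gaps to the right of $t$, so they are positive. Let $\iota$ be another branch, first differing from $\tau$ at digit $k+1$. The two sums have the same terms of levels below $k$.

If $\tau_{k+1}=1$, all the remaining terms of $\iota$ come from gaps to the left of $t$, so they are nonpositive. If $\tau_{k+1}=0$, the remaining terms of $\iota$ sum to at most
$$\sum_{j>k}2^{-j}c_j\le2^{-k}c_{k+1}\le S_{\tau|k},$$
and $S_{\tau|k}$ is a term of $\tau$. This proves the claim.

**Step 5: singularity.** For $|w|=k$, the endpoints of $I_w$ have branches $w000\dots$ and $w111\dots$. Their terms of levels below $k$ coincide. So, on $\mathcal E$,
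$$\Xi(\min I_w)-\Xi(\max I_w)\ge\sum_{j\ge k}2^{-j}=2^{1-k}.$$
Off $\mathcal E$, this difference is nonnegative. By (1) and (12),
$$E_{\mathbb P}\int_{I_w}(-dK)\ge2^{-k}.$$
Sum over the $2^k$ words of length $k$, and let $k\to\infty$. Since $E_{\mathbb P}[-K_1]<\infty$, dominated convergence gives
$$E_{\mathbb P}\int_{\mathcal C}(-dK)\ge1.$$
So $-dK$ charges the null set $\mathcal C$ with positive probability. Every process given by the formula in (2), with $\eta$ pathwise integrable, is absolutely continuous. Hence $K$ is not of that form. ∎

## References

[BL] R. Buckdahn, J. Li, Stochastic differential games and viscosity solutions of Hamilton–Jacobi–Bellman–Isaacs equations, *SIAM J. Control Optim.* 47 (2008).

[BLT] B. Bouchard, G. Loeper, X. Tan, Approximate viscosity solutions of path-dependent PDEs and Dupire's vertical differentiability, arXiv:2107.01956.

[BT] B. Bouchard, X. Tan, On the regularity of solutions of some linear parabolic path-dependent PDEs, arXiv:2310.04308.

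[C] L. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, *Ann. of Math.* 130 (1989).

[CF] R. Cont, D.-A. Fournié, Functional Itô calculus and stochastic integral representation of martingales, *Ann. Probab.* 41 (2013).

[D] B. Dupire, Functional Itô calculus, *Quant. Finance* 19 (2019).

[DHP] L. Denis, M. Hu, S. Peng, Function spaces and capacity related to a sublinear expectation: application to $G$-Brownian motion paths, *Potential Anal.* 34 (2011).

[E] L. C. Evans, Classical solutions of fully nonlinear, convex, second-order elliptic equations, *Comm. Pure Appl. Math.* 35 (1982).

[EPQ] N. El Karoui, S. Peng, M.-C. Quenez, Backward stochastic differential equations in finance, *Math. Finance* 7 (1997).

[ETZ] I. Ekren, N. Touzi, J. Zhang, Viscosity solutions of fully nonlinear parabolic path dependent PDEs, Parts I and II, *Ann. Probab.* 44 (2016).

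[HJPS] M. Hu, S. Ji, S. Peng, Y. Song, Backward stochastic differential equations driven by $G$-Brownian motion, *Stochastic Process. Appl.* 124 (2014).

[HP] M. Hu, S. Peng, Extended conditional $G$-expectations and related stopping times, arXiv:1309.3829.

[K] N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations, *Izv. Akad. Nauk SSSR Ser. Mat.* 46 (1982).

[KS] N. V. Krylov, M. V. Safonov, A property of the solutions of parabolic equations with measurable coefficients, *Izv. Akad. Nauk SSSR Ser. Mat.* 44 (1980).

[NvH] M. Nutz, R. van Handel, Constructing sublinear expectations on path space, *Stochastic Process. Appl.* 123 (2013).

[P92] S. Peng, A generalized dynamic programming principle and Hamilton–Jacobi–Bellman equation, *Stochastics Stochastics Rep.* 38 (1992).

[P19] S. Peng, *Nonlinear Expectations and Stochastic Calculus under Uncertainty*, Springer, 2019.

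[PSZ] S. Peng, Y. Song, J. Zhang, A complete representation theorem for $G$-martingales, *Stochastics* 86 (2014); arXiv:1201.2629.

[PW] S. Peng, F. Wang, BSDE, path-dependent PDE and nonlinear Feynman–Kac formula, *Sci. China Math.* 59 (2016).

[RTZ] Z. Ren, N. Touzi, J. Zhang, Comparison of viscosity solutions of fully nonlinear degenerate parabolic path-dependent PDEs, arXiv:1511.05910.

[RV] F. Russo, P. Vallois, Forward, backward and symmetric stochastic integration, *Probab. Theory Related Fields* 97 (1993).

[S11] Y. Song, Some properties on $G$-evaluation and its applications to $G$-martingale decomposition, *Sci. China Math.* 54 (2011).

[S12] Y. Song, Uniqueness of the representation for $G$-martingales with finite variation, *Electron. J. Probab.* 17 (2012), no. 24.

[S19] Y. Song, Properties of $G$-martingales with finite variation and the application to $G$-Sobolev spaces, *Stochastic Process. Appl.* 129 (2019); arXiv:1607.00616.

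[S26] Y. Song, Predictability and uniqueness of finite-variation decompositions under $G$-expectation, arXiv:2612.08609.

[STZ] H. M. Soner, N. Touzi, J. Zhang, Martingale representation theorem for the $G$-expectation, *Stochastic Process. Appl.* 121 (2011).

[TZ] S. Tang, F. Zhang, Path-dependent optimal stochastic control and viscosity solution of associated Bellman equations, *Discrete Contin. Dyn. Syst.* 35 (2015); arXiv:1210.2078.

[W] L. Wang, On the regularity theory of fully nonlinear parabolic equations, I and II, *Comm. Pure Appl. Math.* 45 (1992).

[Z] J. Zhou, Viscosity solutions to second order path-dependent Hamilton–Jacobi–Bellman equations and applications, *Ann. Appl. Probab.* 33 (2023); arXiv:2005.05309.
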